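\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,enumitem,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\opt}{\mathrm{opt}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\gain}{\mathrm{gain}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\eps}{\varepsilon}

\title{A $(3/2+\eps)$-Approximation for Forest Augmentation\\ and for Weighted 2-Edge-Connectivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent The weighted $2$-Edge-Connected Spanning Subgraph problem ($2$-WECSS) asks for a cheapest network that stays connected when any one edge fails. The factor $2$ of Khuller and Vishkin [JACM'94] has been the best known guarantee for more than thirty years. When all costs are $0$ or $1$, the problem is the Forest Augmentation Problem (FAP), and even there the known factors are barely smaller: $1.9973$ by Grandoni, Jabal Ameli and Traub [STOC'22], and $1.9955$ by Hommelsheim [2025].

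We give a deterministic polynomial-time $(3/2+\eps)$-approximation for $2$-WECSS with arbitrary nonnegative costs, and hence for FAP. The proof has two parts. First, a local search reduces the task to a prize-collecting problem: given vertex prizes whose sum exceeds the optimum by a constant factor, find a $2$-edge-connected subgraph that costs less than the prizes it collects, not counting the two largest. Second, we solve this problem for every constant factor larger than $1$.
\end{abstract}

\section{Introduction}

The simplest kind of fault tolerance that one can demand of a network is that no single edge failure disconnects it. In the \emph{weighted $2$-Edge-Connected Spanning Subgraph problem} ($2$-WECSS) we are given an undirected graph $G=(V,E)$ with costs $c\in\mathbb{Q}_{\ge0}^E$, and we look for a cheapest set $O\subseteq E$ such that $(V,O)$ is $2$-edge-connected. Each edge can be bought only once. Khuller and Vishkin \cite{KV94} gave a $2$-approximation, and Jain \cite{J01} reached the same factor for general survivable network design. Whether $2$-WECSS admits a smaller factor has remained open \cite{HK26}.

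In the \emph{Forest Augmentation Problem} (FAP) a forest is given for free, and we have to make it $2$-edge-connected with as few links from a given set as possible. This is $2$-WECSS with costs in $\{0,1\}$. Grandoni, Jabal Ameli and Traub \cite{GJT22} studied it as a step towards general costs and obtained the factor $1.9973$. A preprint of Hommelsheim \cite{H25} lowers this to $1.9955$, the best factor we are aware of.

We improve the factor to $3/2+\eps$ and remove the restriction on the costs.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$, $2$-WECSS with arbitrary nonnegative costs has a deterministic polynomial-time $(3/2+\eps)$-approximation algorithm.
\end{theorem}

\begin{corollary}
For every constant $\eps>0$, FAP has a deterministic polynomial-time $(3/2+\eps)$-approximation algorithm.
\end{corollary}

The guarantee is relative to the integral optimum, and we prove nothing about the integrality gap of the cut LP. The exponent of the running time grows very quickly with $1/\eps$. Section~\ref{sec:overview} outlines the proof.

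\subsection{Previous and Related Work}

For $2$-WECSS with all costs in $[1,\Delta]$, Hommelsheim and Kollenberg \cite{HK26} recently obtained the factor $2-1/(5\Delta+3)$ relative to the cut LP. Their result excludes zero costs and so does not cover FAP. For unit costs, factors below $5/4$ are known \cite{HLL25}. For the case of FAP in which the forest is a matching, Alimi and M\"omke \cite{AM26} gave a $3/2$-approximation.

If the free edges form a spanning tree, we get the Tree Augmentation Problem. For unit link costs it has a $1.393$-approximation \cite{CTZ21}, and a preprint of Kortsarz \cite{K26} states the factor $4/3$. For arbitrary link costs, Traub and Zenklusen obtained $3/2+\eps$ \cite{TZ22} and extended this to connectivity augmentation \cite{TZ23}. Cohen-Addad, Drygala, Klein and Svensson \cite{CDKS26} improved the factor for trees to $1.49$. So Theorem~\ref{thm:main} comes close to what is known for this special case.

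Several of our ingredients come from earlier work. We start from the directed solution of \cite{KV94}, as one of the two algorithms in \cite{GJT22} does. The potential function of our local search is that of Traub and Zenklusen \cite{TZ22,TZ23}. Covering fractionally heavy cuts cheaply and splitting an instance at light cuts goes back to Adjiashvili \cite{A17}, and it is combined with the ellipsoid method in \cite{CTZ21}. Merging dense cycles to get a dense subgraph of prescribed size, as in Lemma~\ref{lem:chain}, is an idea of Lau, Naor, Salavatipour and Singh \cite{LNSS09} and of Chekuri and Korula \cite{CK08}. Lemma~\ref{lem:overlap} is a fractional relative of the anti-isolation lemma for important separators \cite{M11}.

\section{Preliminaries}

We fix notation in Section~\ref{sec:notation}, list the general tools in Section~\ref{sec:tools}, and recall the directed relaxation in Section~\ref{sec:directed}. All algorithms in this paper are deterministic.

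\subsection{Notation}\label{sec:notation}

Graphs may have parallel edges. Contraction deletes loops, and the remaining edges keep their names. We assume that $G$ is $2$-edge-connected and fix a \emph{root} $r\in V$. A \emph{solution} is the edge set of a $2$-edge-connected spanning subgraph, and $\opt$ is the least cost of a solution. A single vertex counts as $2$-edge-connected.

For $S\subseteq V$, the edges with both ends in $S$ form $E[S]$, and those with exactly one end in $S$ form $\delta(S)$. We write $\delta_K(S)=\delta(S)\cap K$ and $V-r=V\setminus\{r\}$. A set $B$ \emph{splits} $Z$ if $Z\cap B$ and $Z\setminus B$ are both nonempty. For vectors we write $x(K)=\sum_{e\in K}x_e$ and $c\cdot x=\sum_e c_ex_e$.

If $H$ is a solution, then a set $S\subseteq V-r$ is determined by $\delta_H(S)$. Hence, for constant $k$, all such sets with $|\delta_H(S)|\le k$ can be listed in polynomial time.

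\subsection{Rounding, Cycle Covers and the Ellipsoid Method}\label{sec:tools}

\begin{theorem}[Jain \cite{J01}]\label{thm:jain}
Given a graph with nonnegative costs and a collection of vertex pairs, consider the LP
\[
\min\{c\cdot y:\ y\in[0,1]^E,\ y(\delta(B))\ge2\text{ for all $B$ that split a pair}\}.
\]
If it is feasible, one can compute in polynomial time a feasible $0/1$ vector that costs at most twice its value.
\end{theorem}

For $Z\subseteq S\subseteq V$, let $\sigma_S(Z)$ be the value of this LP in the induced graph $G[S]$ for all pairs from $Z$, or $\infty$ if it is infeasible. This value is computable in polynomial time. If it is finite, let $J_S(Z)\subseteq E[S]$ be the edge set computed in Theorem~\ref{thm:jain}. Thus $c(J_S(Z))\le2\sigma_S(Z)$, and $J_S(Z)$ has two edges in $\delta(B)$ whenever $B$ splits $Z$.

\begin{theorem}[Bermond, Jackson and Jaeger \cite{BJJ83}]\label{thm:cover}
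Every bridgeless graph has a list of cycles, repetitions allowed, that covers each edge exactly four times.
\end{theorem}

We use the central-cut ellipsoid method \cite[Section~3.2]{GLS88} in the following form. Let $\mathcal X\subseteq[0,1]^d$ be an unknown box of volume at least $\nu^d$. The method queries points of polynomial encoding length. Only $\mathrm{poly}(d,\log(1/\nu))$ queries in a row can be answered by a halfspace that contains $\mathcal X$ but not the query point.

\subsection{Directed Solutions}\label{sec:directed}

Each edge $e$ gives two opposite arcs of cost $c_e$. A \emph{directed solution} is a set $D$ of such arcs, none of them entering $r$, that enters every nonempty $B\subseteq V-r$ at least twice. The set $E_D$ of its underlying edges is a solution. By Edmonds' branching theorem, a digraph with this cut property contains two arc-disjoint spanning arborescences rooted at $r$ \cite[Chapter~53]{S03}. A cheapest directed solution can be computed in polynomial time and costs at most $2\,\opt$ \cite{KV94}.

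\section{Overview of Our Approach}\label{sec:overview}

We maintain a directed solution $D$. Following \cite{TZ22}, we measure it by a potential $\Phi(D)$, to which an edge $e$ contributes $c_e$ if $D$ contains exactly one of its arcs, and $\frac32c_e$ if $D$ contains both. Let each edge of $E_D$ divide its cost equally among its arcs in $D$. The \emph{prize} $\pi_D(v)$ of a vertex is the total share of the arcs entering $v$. Then
\begin{equation}\label{eq:potential}
\pi_D(V)=c(E_D)\le\Phi(D)\le\tfrac32\,c(E_D).
\end{equation}
If we buy a $2$-edge-connected subgraph, we can drop all but two of the arcs that enter its vertices. This leads to the following definition.

\begin{definition}[gain]
Let $\pi\in\mathbb Q^V_{\ge0}$ with $\pi(r)=0$. For $W\subseteq V$, let $\val(W)=\pi(W)$ if $r\in W$, and otherwise let $\val(W)=\min\{\pi(W\setminus Y):|Y|\le2\}$. For $K\subseteq E$, let
\[
\gain(K)=\sum_W\val(W)-c(K),
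\]
where $W$ ranges over the vertex sets of the $2$-edge-connected components of $(V,K)$.
\end{definition}

It follows directly from the definition that
\begin{equation}\label{eq:super}
\val(W)\ge\val(W_1)+\dots+\val(W_j)\qquad\text{for disjoint }W_1,\dots,W_j\subseteq W.
\end{equation}
From now on $\alpha$ is a constant such that $1/\alpha\ge20$ is an integer. Theorem~\ref{thm:main} rests on two lemmas.

\begin{lemma}\label{lem:exchange}
Given a directed solution $D$ and a $2$-edge-connected subgraph $(W,K)$ of $G$, we can compute in polynomial time a directed solution $D'$ with $\Phi(D')\le\Phi(D)-\val(W)+\frac32c(K)$, where $\val$ refers to $\pi_D$.
\end{lemma}

\begin{lemma}\label{lem:search}
There is a polynomial-time algorithm that, given $G$, $r$, $c$ and $\pi$ with $\pi(V)>0$, returns an edge set $K$ with $\gain(K)\ge\alpha^2\pi(V)$ or fails. It does not fail if $\opt\le(1-10\alpha)\pi(V)$.
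\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Start with a cheapest directed solution $D$, so that $\Phi(D)\le2\,\opt$. If it has cost $0$ we are done, so assume $\opt>0$. Apply Lemma~\ref{lem:search} with costs $\frac32c$ and prizes $\pi_D$. If the algorithm fails, return $E_D$. In this case $\frac32\opt>(1-10\alpha)c(E_D)$, which gives the claimed factor for small enough $\alpha$.

Otherwise some $2$-edge-connected component $(W,K')$ of the returned set has $\val(W)-\frac32c(K')\ge\alpha^2\pi_D(V)/|V|$. Apply Lemma~\ref{lem:exchange} to it and repeat. By \eqref{eq:potential}, each iteration multiplies $\Phi$ by at most $1-2\alpha^2/(3|V|)$. Since $\Phi\ge\opt$ throughout, there are $O(|V|/\alpha^2)$ iterations.
\end{proof}

Lemma~\ref{lem:exchange} has a short proof, given in Section~\ref{sec:exchange}. The rest of the paper is about Lemma~\ref{lem:search}.

\subsection{Overview of the Search for a Positive Gain}

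Suppose the prizes exceed the cost of a solution $O$. By merging cycles of $O$, one finds a short chain of $2$-edge-connected subgraphs whose prizes exceed its cost. Such a chain has bridges, so its two ends still have to be connected to the root. To control the cost of this we use a vector $x$ that serves as a rough guess of $O$. All cuts of large $x$-value can be repaired together for a small fraction of $c\cdot x$, so only the cuts of small $x$-value need attention.

\begin{definition}[guided instance]
A \emph{guided instance} consists of $G$, $r$, $c$ and $\pi$ as above, a solution $H$, and a vector $x\in[0,1]^E$ with $x_e=1$ for all $e\in H$. Every vertex of positive prize is required to have at most two incident edges that do not end in $r$.
\end{definition}

The next lemma says that we either find a positive gain, or obtain a linear function $\ell$ that distinguishes $x$ from $O$.

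\begin{lemma}\label{lem:guided}
Given a guided instance with $\pi(V)=1$ and $c\cdot x\le4$, we can compute in polynomial time a set $K\subseteq E$ and a vector $\ell\in\mathbb Q^E_{\ge0}$ with $\ell\cdot x\le2\alpha$ such that every solution $O$ satisfies
\[
\gain(K)\ \ge\ \tfrac\alpha2\bigl(1-(1+2\alpha)c(O)-\ell(O)\bigr)-\alpha^2 .
\]
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:search}]
Scale $c$ and $\pi$ so that $\pi(V)=1$. Attach to each $v\ne r$ a new vertex by two parallel edges of cost $0$, and move the prize of $v$ there. This does not change $\opt$. By \eqref{eq:super}, restricting an edge set to the original graph does not decrease its gain. Compute a solution $H$ with $c(H)\le2\,\opt$.

We run the ellipsoid method on the coordinates $x_e$ with $e\notin H$, keeping $x_e=1$ on $H$, and we set $\nu=1/(2+c(E))$. If a query $x$ violates $x\in[0,1]^E$ or $c\cdot x\le4$, we answer with the violated inequality. Otherwise we apply Lemma~\ref{lem:guided}. If $\gain(K)\ge\alpha^2$ we return $K$, and if not we answer with $\{x':\ell\cdot x'>\ell\cdot x\}$. We fail if this set is empty or if the bound on the number of queries is exceeded.

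Suppose that a solution $O$ has $c(O)\le1-10\alpha$. Let $\mathcal X$ be the box given by $x'_e\in[\frac12,1]$ for $e\in O\setminus H$ and $x'_e\in[0,\nu]$ for $e\notin O\cup H$. Its points satisfy $c\cdot x'\le c(H)+c(O)+1\le4$. We have $(1+2\alpha)c(O)\le1-8\alpha$, so $\gain(K)<\alpha^2$ implies $\ell(O)>4\alpha$. Then $\ell\cdot x'>2\alpha\ge\ell\cdot x$ for all $x'\in\mathcal X$. Thus every answer contains $\mathcal X$, and the algorithm does not fail.
\end{proof}

\subsection{Overview of the Algorithm for a Guided Instance}

We use the following constants. Each depends only on $\alpha$ and on the ones before it:
\begin{gather*}
\kappa=40/\alpha^2,\qquad t=\lceil\exp(\kappa)\rceil,\qquad q=\kappa t+1,\qquad M=4\kappa tq^2,\\
\eta=\alpha/(12M),\qquad N=4/\eta,\qquad \beta=\eta/40,\qquad \theta=\beta^2,\qquad\lambda=6/\theta,\\
k_0=20N\kappa q,\qquad k_{j+1}=20\lambda k_j^2/\theta,\qquad m=k_{T+1},
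\end{gather*}
where $T$ is the least integer with $(1-\theta/2)^T\le\theta$. The numbers $N$ and $k_j$ are integers.

Consider a set with a small cut, in which any few vertices can be connected for much less than the total prize of the set. It can be handled almost independently of the rest of the graph.

\begin{definition}[compact set]
In a guided instance, a set $S\subseteq V-r$ with $\pi(S)>0$ is \emph{$k$-compact} if
\begin{itemize}[itemsep=0pt]
\item $x(\delta(S))\le k$,
\item $\pi(v)\le\beta\pi(S)$ for all $v\in S$, and
\item $\sigma_S(Z)\le\beta\pi(S)$ for all $Z\subseteq S$ with $|Z|\le k+1$.
\end{itemize}
It is \emph{compact} if it is $k$-compact for some $k\in\{1,\dots,m\}$. A guided instance without compact sets is \emph{irreducible}.
\end{definition}

In Section~\ref{sec:split} we split a guided instance into irreducible ones. In these we connect vertices to the root. Call $(K,W)$, with $K\subseteq E$ and $W\subseteq V-r$, a \emph{rooted pair} if $|\delta_K(B)|\ge2$ for every $B\subseteq V-r$ that meets $W$. A union of rooted pairs is a rooted pair.

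\begin{lemma}\label{lem:irreducible}
Given an irreducible instance, we can compute in polynomial time a rooted pair $(K,W)$ and a vector $\omega\in\mathbb Q_{\ge0}^E$ with $\omega\cdot x\le M(\pi(V)+c\cdot x)$ such that every solution $O$ satisfies
\[
\pi(W)-c(K)\ \ge\ \tfrac\alpha2\bigl(\pi(V)-(1+2\alpha)c(O)-2\eta\,\omega(O)\bigr)-\tfrac4\kappa\,c\cdot x .
\]
\end{lemma}

We prove this in Section~\ref{sec:irreducible} by collecting chains greedily. The chains may have arbitrarily many edges, so we cannot enumerate them. However, each of them lies in a vertex set with a cut of constant size. In an irreducible instance, such a set can be taken apart along cuts of constant size until only a negligible remainder is left. This gives the following lemma, proved by dynamic programming in Section~\ref{sec:dp}.

\begin{lemma}\label{lem:dp}
Given an irreducible instance and prizes $0\le\pi'\le\pi$, let $f(K,W)=\pi'(W)-(1+\alpha)c(K)$. We can compute in polynomial time a rooted pair $(K,W)$ such that
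\[
f(K,W)\ \ge\ f(K^*,W^*)-\eta\Bigl(\pi(U)+\sum_{e\in E[U]}c_ex_e+c(K^*)\Bigr)
\]
for every rooted pair $(K^*,W^*)$ and every $U\subseteq V-r$ with $W^*\subseteq U$, $K^*\subseteq E[U\cup\{r\}]$ and $x(\delta(U))+|\delta_{K^*}(U)|\le k_0$.
\end{lemma}

\section{The Local Search Step}\label{sec:exchange}

\begin{proof}[Proof of Lemma~\ref{lem:exchange}]
If $r\in W$, remove from $D$ all arcs with head in $W$. If $r\notin W$, contract $W$ in $D$ and take two arc-disjoint spanning arborescences of the contracted digraph. They use exactly two arcs entering $W$. Keep these two and remove all other arcs with head in $W$. In both cases, add both arcs of every edge of $K$, except for arcs entering $r$, and call the result $D'$.

Let $\emptyset\ne B\subseteq V-r$. If $B$ splits $W$, two of the added arcs enter it. If $B\cap W=\emptyset$, no arc entering $B$ was removed. If $W\subseteq B$, each of the two arborescences enters $B$, and they are contained in $D'$. So $D'$ is a directed solution.

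The shares of the removed arcs add up to at least $\val(W)$. Removing arcs lowers $\Phi$ by at least their total share: an edge that loses its only arc saves $c_e$, an edge that loses one of two arcs saves $\frac12c_e$, and an edge that loses both saves $\frac32c_e$. The added arcs raise $\Phi$ by at most $\frac32c(K)$.
\end{proof}

\section{From Guided to Irreducible Instances}\label{sec:split}

In this section we derive Lemma~\ref{lem:guided} from Lemma~\ref{lem:irreducible}.

A compact set $S$ has $|\delta_H(S)|\le m$, so all compact sets can be found in polynomial time. Suppose there is one, and let $S$ be an inclusion-wise minimal one. Choose $k\le m$ such that $S$ is $k$-compact, choose any $s\in S$, and let $P=2\beta\pi(S)/k$. We form two guided instances, in which $H$, $x$ and all data not mentioned are inherited.
\begin{itemize}
\item In the \emph{inner instance}, $(V\setminus S)\cup\{s\}$ is contracted to the root, which has prize $0$. The remaining edges of $\delta(S)$ get cost $P$.
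\item In the \emph{outer instance}, $S$ is contracted to a vertex of prize $0$. The cost of each edge of $\delta(S)$ is increased by $P$.
\end{itemize}
Denote their costs by $c_\inn$ and $c_\out$. Whether a set is compact depends only on the graph it induces, with its costs and prizes, and on the $x$-value of its cut. So the inner instance is irreducible by the minimality of $S$.

\begin{lemma}\label{lem:lift}
Given an edge set $K_\out$ of the outer instance and a rooted pair $(K_\inn,W_\inn)$ of the inner instance, we can compute in polynomial time a set $K\subseteq E$ with
\[
\gain(K)\ \ge\ \gain_\out(K_\out)+\pi(W_\inn)-c_\inn(K_\inn)-4\beta\pi(S).
\]
\end{lemma}
\begin{proof}
Let $j$ be the number of edges of $K_\out\cup K_\inn$ in $\delta(S)$, and let $Z$ consist of $s$ and the ends of these edges in $S$. Divide $Z\setminus\{s\}$ into at most $\lceil j/k\rceil$ groups of size at most $k$, and add $s$ to each group. The coordinate-wise maximum of optimal LP vectors for the groups shows that $\sigma_S(Z)\le\lceil j/k\rceil\beta\pi(S)$. Hence $c(J_S(Z))\le2\beta\pi(S)+jP$, and the set $K=K_\out\cup(K_\inn\cap E[S])\cup J_S(Z)$ satisfies
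\[
c(K)\le c_\out(K_\out)+c_\inn(K_\inn)+2\beta\pi(S).
\]

Let $u,v\notin S$ lie in the same $2$-edge-connected component of $K_\out$, and let $B\subseteq V$ split $\{u,v\}$. If $B$ splits $Z$, then $J_S(Z)$ has two edges in $\delta(B)$. Otherwise, put the contracted vertex on the side of $Z$. This gives a cut of the outer instance that contains the same edges of $K_\out$ as $\delta(B)$, and there are at least two of them. So $u$ and $v$ lie in the same $2$-edge-connected component of $K$.

Next, let $v\in W_\inn$, and let $B\subseteq V$ contain $v$ but not $s$. If $B$ meets $Z$, it splits $Z$. Otherwise, consider two edges of $K_\inn$ that leave $B\cap S$ in the inner instance. Their ends in $B\cap S$ are not in $Z$, so they lie in $E[S]$ and hence in $\delta_K(B)$. So $W_\inn$ lies in the $2$-edge-connected component of $K$ that contains $s$.

Finally, $\val(W_\inn)\ge\pi(W_\inn)-2\beta\pi(S)$, and deleting the contracted vertex from a set does not change its value. The claim follows from \eqref{eq:super}.
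\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:guided}]
Split the instance as above and continue with the outer instance until it is irreducible. A compact set has at least two vertices, so there are fewer than $|V|$ splits. Let $I_1,I_2,\dots$ be the inner instances together with the last outer instance. Let $c_i$ be the cost vector of $I_i$, extended by zeros to $E$, and let $\Pi_i$ be its total prize.

Contracted vertices have prize $0$, so the numbers $\pi(S)$ of all splits add up to at most $1$. A split loses only the prize $\pi(s)\le\beta\pi(S)$. Hence $1-\beta\le\sum_i\Pi_i\le1$. For $e\in E$, let $g_e$ be the sum of $2P$ over all splits with $e\in\delta(S)$. Then
\[
\sum_ic_i\le c+g,\qquad g\cdot x\le4\beta,\qquad\text{and so}\qquad\sum_ic_i\cdot x\le5 .
\]
Apply Lemma~\ref{lem:irreducible} to each $I_i$ to get a rooted pair and a vector $\omega_i$, again extended by zeros. Put $\ell=2g+2\eta\sum_i\omega_i$. Then $\ell\cdot x\le8\beta+12\eta M\le2\alpha$.

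In the last outer instance, the rooted pair $(K_i,W_i)$ has $\gain(K_i)\ge\pi(W_i)-c_i(K_i)$. Starting there, undo the splits with Lemma~\ref{lem:lift} to obtain $K$. A solution $O$ induces a solution of every $I_i$, so
\begin{align*}
\gain(K)&\ge\frac\alpha2\sum_i\bigl(\Pi_i-(1+2\alpha)c_i(O)-2\eta\,\omega_i(O)\bigr)-\frac{20}\kappa-4\beta\\
&\ge\frac\alpha2\bigl(1-(1+2\alpha)c(O)-\ell(O)\bigr)-\frac{20}\kappa-5\beta .
\end{align*}
Both $20/\kappa$ and $5\beta$ are at most $\alpha^2/2$.
\end{proof}

\section{An Algorithm for Irreducible Instances}\label{sec:irreducible}

In this section we derive Lemma~\ref{lem:irreducible} from Lemma~\ref{lem:dp}. We first give each vertex a price for connecting it to the root. Then we show that, as long as enough prize is left, some chain can pay for its edges and for the prices of its two ends.

\subsection{Pockets and Prices}

A nonempty set $B\subseteq V-r$ is \emph{light} if $x(\delta(B))\le\kappa$. A light set is a \emph{pocket} if, for every partition of it into two nonempty sets, the edges between them have total $x$-value at least $1$. All pockets can be listed in polynomial time.

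\begin{lemma}\label{lem:pocket}
If $B$ is light and $v\in B$, there is a pocket $B'$ with $v\in B'\subseteq B$ and $\delta_H(B')\subseteq\delta(B)$.
\end{lemma}
\begin{proof}
Let $B'$ be a minimal light set with these two properties. Suppose it has a partition into $B_1\ni v$ and $B_2\neq\emptyset$ with $x$-value $\xi<1$ between them. No edge of $H$ joins $B_1$ and $B_2$, so $\delta_H(B_1)\subseteq\delta(B)$. Since $x(\delta(B_2))\ge2$, we have $x(\delta(B_1))=x(\delta(B'))-x(\delta(B_2))+2\xi\le\kappa$. This contradicts minimality.
\end{proof}

\begin{lemma}\label{lem:overlap}
Let $B_1,\dots,B_j$ be pockets with a common vertex, such that each contains a vertex that lies in none of the others. Then $j\le t$.
\end{lemma}
\begin{proof}
Let $n(v)$ be the number of these pockets that contain $v$. On each $B_i$ the function $\ln n$ takes the values $0$ and $\ln j$. So every threshold between these values partitions $B_i$ into two nonempty sets, which have $x$-value at least $1$ between them. Integrating over the thresholds gives
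\[
\sum_{e=uv\in E[B_i]}x_e\,|\ln n(u)-\ln n(v)|\ \ge\ \ln j .
\]
An edge $uv$ lies in at most $\min\{n(u),n(v)\}$ of the sets $E[B_i]$. If this minimum is positive, then
\[
\min\{n(u),n(v)\}\cdot|\ln n(u)-\ln n(v)|\ \le\ |n(u)-n(v)|\ \le\ |\{i:uv\in\delta(B_i)\}| .
\]
Summing over $i$ yields $j\ln j\le\sum_ix(\delta(B_i))\le j\kappa$.
\end{proof}

Let $V_0$ be the union of all pockets. By Lemma~\ref{lem:pocket} it contains every light set. Let $\Gamma(v)$ be the union of the pockets that contain $v$, and let $H_v$ be the set of edges of $H$ with an end in $\Gamma(v)$. The \emph{price} of $v$ is $p(v)=c(H_v)$; in particular $p(r)=0$. Since $H$ is a solution, Lemma~\ref{lem:pocket} gives
\begin{equation}\label{eq:price}
|\delta_{H_v}(B)|\ge2\qquad\text{for every light set $B$ that contains $v$.}
\end{equation}

\begin{lemma}\label{lem:parts}
We can compute in polynomial time a partition $\mathcal C$ of $V_0$ such that $x(\delta(C))\le\kappa q$ for all $C\in\mathcal C$, and $\sum_{C\in\mathcal C}\max_{v\in C}p(v)\le2tq\;c\cdot x$.
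\end{lemma}
\begin{proof}
The inclusion-wise maximal pockets cover $V_0$. Let $A_1,A_2,\dots$ be a minimal subfamily that still covers $V_0$. By Lemma~\ref{lem:overlap}, each vertex lies in at most $t$ of the $A_i$.

We claim that any pocket $B$ meets at most $q$ of the $A_i$. If $A_i\ne B$ meets $B$, then $B$ splits $A_i$, because $A_i$ is maximal. Hence $x(\delta(B)\cap E[A_i])\ge1$. Each edge lies in at most $t$ of the sets $E[A_i]$, so there are at most $\kappa t$ such indices $i$. This proves the claim.

Let $\mathcal C$ consist of the nonempty sets $C_i=A_i\setminus\bigcup_{j<i}A_j$. Every edge of $\delta(C_i)$ lies in $\delta(A_j)$ for some $A_j$ that meets $A_i$, possibly $A_i$ itself. So $x(\delta(C_i))\le\kappa q$.

Let $v_C$ be a vertex of largest price in $C$. An edge $uu'\in H$ belongs to $H_{v_C}$ only if $v_C\in\Gamma(u)\cup\Gamma(u')$. By Lemma~\ref{lem:overlap}, a minimal family of pockets containing $u$ with union $\Gamma(u)$ has at most $t$ members. So $\Gamma(u)$ meets at most $tq$ sets of $\mathcal C$, and the same holds for $u'$. Hence $\sum_Cp(v_C)\le2tq\,c(H)\le2tq\;c\cdot x$.
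\end{proof}

We call the sets in $\mathcal C$ \emph{parts} and define
\[
\mu(C)=\pi(C)+\sum_{e\in E[C]\cup\delta(C)}c_ex_e+\max_{v\in C}p(v),\qquad\qquad\omega_e=\sum_{C\in\mathcal C:\ e\in\delta(C)}\mu(C).
\]
Lemma~\ref{lem:parts} gives $\omega\cdot x\le\kappa q\sum_C\mu(C)\le M(\pi(V)+c\cdot x)$, as required in Lemma~\ref{lem:irreducible}.

Let $G^+$ arise from $G$ by contracting $V\setminus V_0$ to the root and adding, for each $v\in V_0$, two parallel \emph{virtual edges} between $v$ and $r$. Each has cost $p(v)$ and $x$-value $0$. Subsets of $V_0$ keep their induced graphs, their prizes and the $x$-values of their cuts. So $G^+$, with prize $0$ at the root, is again an irreducible instance.

\subsection{Finding a Profitable Chain}

\begin{lemma}\label{lem:chain}
Let $0\le\pi'\le\pi$ be prizes on $V_0$, and let $O$ be a solution of $G$ with $\pi'(V_0)>(1+2\alpha)c(O)+2\eta\,\omega(O)$. Then the algorithm of Lemma~\ref{lem:dp}, applied to $G^+$ and $\pi'$, returns a rooted pair with $f(K,W)>0$.
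\end{lemma}
\begin{proof}
View $O$ as a $2$-edge-connected spanning subgraph of $G^+$. Call an edge of $O$ \emph{marked} if it does not lie inside a part. Each end $a$ of a marked edge $e$ satisfies $p(a)\le\omega_e$. For a subgraph $Q$ of $O$, let
\[
h(Q)=\pi'(V(Q))-(1+2\alpha)c(Q)-\eta\,\omega(Q).
\]
We first find a connected subgraph $Q$ of $O$ and vertices $a,a'\in V(Q)$, possibly equal, such that
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item $Q$ has at least one and at most $6N$ marked edges,
\item every bridge of $Q$ separates $a$ from $a'$, and
\item $h(Q)>2(p(a)+p(a'))$.
\end{enumerate}

A \emph{blob} is a $2$-edge-connected subgraph $X$ of $O$ with fewer than $N$ marked edges and with $h(X)\ge\eta\,\omega(X)$. Single vertices are blobs. Cover the vertices of $G^+$ by as few vertex-disjoint blobs as possible. If there is only one blob, take it as $Q$, with $a=a'=r$. The hypothesis gives $h(Q)>0$ and $V_0\ne\emptyset$, so (i)--(iii) hold.

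Otherwise, contract the blobs in $O$ and apply Theorem~\ref{thm:cover}. Each edge between blobs lies on four of the cycles, and each blob lies on at least four. Expand each cycle to the subgraph of $O$ that consists of its edges and its blobs, and sum $h-\eta\omega$ over these subgraphs. Blobs contribute nonnegative amounts, so the sum is at least $4\bigl(\pi'(V_0)-(1+2\alpha)c(O)-2\eta\,\omega(O)\bigr)>0$. Thus some cycle of blobs $R$ has $h(R)>\eta\,\omega(R)$. It is $2$-edge-connected and contains at least two blobs. By the choice of the cover, it has at least $N$ marked edges.

Orient the cycle, and call a blob together with the next cycle edge a \emph{unit}. A unit has at most $N$ marked edges. So we can group the units greedily into $j\ge1$ consecutive segments, each with between $N$ and $3N$ marked edges. In the $i$-th segment, choose a marked edge $e_i$ of least $\omega$-value, and let $a_i$ be an end of $e_i$ in the blob of its unit. Then
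\[
4\sum_{i=1}^jp(a_i)\ \le\ \frac4N\,\omega(R)\ =\ \eta\,\omega(R)\ <\ h(R).
\]
If $j=1$, take $Q=R$ and $a=a'=a_1$. If $j\ge2$, let $Q_i$ be the chain of blobs that runs forward along $R$ from the blob of $a_i$ to the blob of $a_{i+1}$, with indices modulo $j$. It contains $e_i$ and lies within two segments, so $(Q_i,a_i,a_{i+1})$ satisfies (i) and (ii). The chains cover the blobs of the $a_i$ twice and the rest of $R$ once. Hence $\sum_ih(Q_i)\ge h(R)$, and one of them satisfies (iii).

Let $K^*$ consist of the edges of $Q$, a virtual edge at $a$, and a different virtual edge at $a'$. No virtual edge is needed at an end that equals $r$. Let $W^*=V(Q)\setminus\{r\}$. This is a rooted pair. Indeed, let $B\subseteq V_0$ meet $W^*$. If $Q$ has no edge in $\delta(B)$, then $B$ contains $a$ and $a'$. If $Q$ has exactly one edge in $\delta(B)$, then $B$ contains one of them by (ii). In both cases the virtual edges supply what is missing. Moreover, (iii) and $1+2\alpha\le2$ give
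\begin{equation}\label{eq:slack}
f(K^*,W^*)>\alpha\,c(K^*)+\eta\,\omega(Q).
\end{equation}

Let $U$ be the union of the parts that meet $Q$. Since $Q$ is connected and has a marked edge, each such part $C$ has an edge of $Q$ in $\delta(C)$. So there are at most $12N$ of these parts, and
\[
x(\delta(U))+|\delta_{K^*}(U)|\le12N\kappa q+6N+2\le k_0 .
\]
For the same reason, $\pi(U)+\sum_{e\in E[U]}c_ex_e\le\sum_{C\subseteq U}\mu(C)\le\omega(Q)$. The error term in Lemma~\ref{lem:dp} is therefore at most $\eta\,\omega(Q)+\eta\,c(K^*)$. As $\eta\le\alpha$, the claim follows from \eqref{eq:slack}.
\end{proof}

\subsection{Collecting Chains and Covering the Heavy Cuts}

\begin{proof}[Proof of Lemma~\ref{lem:irreducible}]
Start with $\pi'=\pi$ on $V_0$ and apply Lemma~\ref{lem:dp} to $G^+$. While the returned pair has positive $f$-value, record it, set $\pi'$ to zero on its vertex set, and repeat. There are at most $|V|$ successful rounds. Let $(K^+,W^+)$ be the union of the recorded pairs, and let $W=W^+\cup\bigl((V-r)\setminus V_0\bigr)$.

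Each prize is collected at most once, so $(1+\alpha)c(K^+)\le\pi(W)$. By Lemma~\ref{lem:chain}, the final prizes $\pi'$ satisfy, for every solution $O$,
\begin{equation}\label{eq:collected}
\pi(W)=\pi(V)-\pi'(V_0)\ \ge\ \pi(V)-(1+2\alpha)c(O)-2\eta\,\omega(O).
\end{equation}

Let $K_1\subseteq E$ arise from $K^+$ by replacing the virtual edges at each vertex $v$ by $H_v$. Then $c(K_1)\le c(K^+)$. Put $y_e=1$ for $e\in K_1$ and $y_e=2x_e/\kappa$ for all other edges of $G$. We claim that $y(\delta(B))\ge2$ for every $B\subseteq V-r$ that meets $W$. This is clear if $B$ is not light. If $B$ is light, then $B\subseteq V_0$ and $B$ meets $W^+$, so $K^+$ has two edges leaving $B$. Either both are in $K_1$, or $B$ contains a vertex $v$ with $H_v\subseteq K_1$ and \eqref{eq:price} applies.

Apply Theorem~\ref{thm:jain} to the pairs $\{v,r\}$ with $v\in W$, treating the edges of $K_1$ as free. We get a rooted pair $(K,W)$ with
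\[
c(K)\ \le\ c(K_1)+\frac4\kappa\,c\cdot x\ \le\ \Bigl(1-\frac\alpha2\Bigr)\pi(W)+\frac4\kappa\,c\cdot x .
\]
Together with \eqref{eq:collected}, this proves the lemma.
\end{proof}

\section{Dynamic Programming along Small Cuts}\label{sec:dp}

It remains to prove Lemma~\ref{lem:dp}. Fix an irreducible instance, and let $(K^*,W^*)$ and $U$ be as in that lemma. We may assume $U\ne\emptyset$, since the algorithm will also consider the empty pair. Section~\ref{sec:decomposition} constructs a decomposition of $U$ that is used only in the analysis. Section~\ref{sec:table} gives the algorithm.

\subsection{Decomposing a Set without Compact Subsets}\label{sec:decomposition}

A \emph{decomposition} of a set $S$ is a binary tree of nonempty sets with root $S$, in which each inner node is the disjoint union of its two children. Initially, let $z_e=1$ for $e\in K^*$ and $z_e=x_e$ otherwise. During the construction we will \emph{raise} some further entries of $z$ to $1$. With respect to the current $z$, let
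\[
\vol(S)=\pi(S)+\sum_{e\in E[S]}c_ez_e,
\]
and let $I[S]$ be the graph on $S$ formed by the edges of $E[S]$ with $z_e=1$. It contains $H\cap E[S]$. We call $S$ \emph{solid} if $I[S]$ is $2$-edge-connected. The \emph{width} of a decomposition is the largest value $z(\delta(S'))$ of one of its sets $S'$. Let $\Lambda$ be the initial value of $\vol(U)$, and let $Z_S$ be the set of ends in $S$ of the edges in $\delta_{K^*}(S)$.

\begin{lemma}\label{lem:decomposition}
The set $U$ has a decomposition of width at most $m$ such that $\sum_S\bigl(\pi(S)+\sigma_S(Z_S)\bigr)\le10\beta\Lambda$, where $S$ ranges over the leaves that are not singletons.
\end{lemma}

We alternate between two steps. The first makes the sets solid at a small increase in volume. The second removes a larger fraction of the volume. This fraction does not depend on the width, so a constant number of rounds suffices even though the width grows.

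\begin{lemma}\label{lem:solid}
Let $S\subseteq V-r$ with $z(\delta(S))\le k$. We can raise entries of $z$ in $E[S]$, increasing $\vol(S)$ by at most $\frac\theta2\vol(S)$, so that $S$ has a decomposition of width at most $4\lambda k^2$ with solid leaves.
\end{lemma}
\begin{proof}
Each component of $I[S]$ is incident with an edge of $\delta_H(S)$, so there are at most $k$ components. While the edges between some two components have total $z$-value at least $\lambda$, raise the cheapest of them. Its cost is at most $1/\lambda$ times their contribution to the volume, and different iterations concern disjoint edge sets. So the volume grows by at most $\vol(S)/\lambda$. Afterwards, the edges between different components have total $z$-value at most $\lambda k^2/2$.

Now consider one component. Each of its bridges divides its vertices into two sides. Call the bridge \emph{heavy} if the edges between the two sides have total $z$-value at least $\lambda+1$. In the subgraph of $G$ induced by the component, the vector that is $1$ on $I[S]$ and $z/\lambda$ elsewhere has value at least $2$ on every cut that separates the ends of a heavy bridge. Indeed, such a cut either contains a second edge of $I[S]$ or is the cut between the two sides. Apply Theorem~\ref{thm:jain} to these pairs, treating the edges of $I[S]$ as free, and raise the selected edges. Over all components, this adds at most $2/\lambda$ times the original volume. The total increase is thus at most a fraction $3/\lambda=\theta/2$. Every remaining bridge was a bridge before, was not heavy, and has no newly raised edge between its sides.

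Decompose $S$ by splitting off the components one at a time, and then cutting the bridges one at a time. The leaves are solid. Consider a set obtained by cutting bridges. The bridges that leave it cut off disjoint branches of its component. Each branch is left by two edges of $H$, so by an edge of $\delta_H(S)$. Hence there are at most $k$ such bridges, and the width is at most $k+\lambda k^2/2+k(\lambda+1)\le4\lambda k^2$.
\end{proof}

\begin{lemma}\label{lem:progress}
Let $S\subseteq V-r$ be solid, with $|S|\ge2$ and $z(\delta(S))\le k$ for an integer $k\le m$. Then one of the following holds:
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item $\pi(S)+\sigma_S(Z_S)\le4\beta\,\vol(S)$;
\item $S$ has a decomposition of width at most $5k/\theta$ whose non-singleton leaves have total volume at most $(1-\theta)\vol(S)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We distinguish three cases.

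\medskip\noindent\textbf{Case 1:} Some $v\in S$ has $\pi(v)>\theta\,\vol(S)$.

Split $S$ into $\{v\}$ and $S\setminus\{v\}$. As $v$ has positive prize, at most two edges join these sets. So (b) holds.

\medskip\noindent\textbf{Case 2:} Some $Z\subseteq S$ with $|Z|\le k+1$ has $\sigma_S(Z)>2\theta\,\vol(S)$.

Build a network on $S$ as follows. Each $e\in E[S]$ gives, in each direction, an arc of capacity $\theta z_e$ and cost $0$. Each edge $e$ of $I[S]$ also gives, in each direction, an arc of capacity $1-\theta$ and cost $c_e$. Fix $s\in Z$. For each $v\in Z\setminus\{s\}$, take a minimum-cost flow of value $2$ from $s$ to $v$; it exists because $S$ is solid. By LP duality there is a potential $\varphi_v:S\to\mathbb R$ with the following property. An arc $(u,u')$ is saturated if $\varphi_v(u')-\varphi_v(u)$ is larger than its cost, and it carries no flow if this difference is smaller than its cost.

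Consider a level set $B=\{u\in S:\varphi_v(u)\le\tau\}$. All arcs of cost $0$ that leave $B$ are saturated, and no flow enters $B$. The net flow out of $B$ is at most $2$, so
\begin{equation}\label{eq:level}
z(\delta(B)\cap E[S])\le2/\theta .
\end{equation}
Call two vertices equivalent if every $\varphi_v$ takes the same value on them. Decompose $S$ into the equivalence classes by splitting repeatedly along level sets. Each set of this decomposition is defined by restricting each of the at most $k$ potentials to an interval. By \eqref{eq:level}, the width is at most $k+2k\cdot2/\theta\le5k/\theta$.

Let $F$ be the set of edges of $I[S]$ between different classes. Put $y_e=1$ if $e\in F$ or $c_e=0$, and $y_e=\theta z_e$ for all other $e\in E[S]$. An arc of positive cost carries flow only if its edge is in $F$. So each flow sends at most $y_e$ over $e$ in either direction, and $y$ is feasible for the LP that defines $\sigma_S(Z)$. Therefore
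\[
2\theta\,\vol(S)<\sigma_S(Z)\le\theta\,\vol(S)+c(F).
\]
The edges of $F$ contribute $c(F)>\theta\,\vol(S)$ to the volume of $S$ and nothing to the volumes of the classes. So (b) holds.

\medskip\noindent\textbf{Case 3:} Neither of the previous cases applies.

We have $x(\delta(S))\le k$, but $S$ is not $k$-compact. So $\pi(S)=0$, or $\beta\pi(S)<\pi(v)\le\theta\,\vol(S)$ for some $v$, or $\beta\pi(S)<\sigma_S(Z)\le2\theta\,\vol(S)$ for some $Z$. Since $\theta=\beta^2$, each alternative gives $\pi(S)\le2\beta\,\vol(S)$. Moreover $|Z_S|\le k$, so $\sigma_S(Z_S)\le2\theta\,\vol(S)$. Thus (a) holds.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:decomposition}]
We grow the decomposition in rounds $j=0,\dots,T-1$. At the start of round $j$ some leaves are \emph{active}. Each active leaf $S$ has $z(\delta(S))\le k_j$, and their total volume is at most $(1-\theta/2)^j\Lambda$. Initially, $U$ is the only set, and it is active.

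In round $j$, apply Lemma~\ref{lem:solid} to each active leaf. Then apply Lemma~\ref{lem:progress}, with $k=4\lambda k_j^2$, to each resulting leaf that is not a singleton. In outcome (a) the set stays a leaf for good. In outcome (b) we decompose it, and its non-singleton leaves are active in the next round. The invariant is maintained because $5k/\theta=k_{j+1}$ and $(1+\theta/2)(1-\theta)\le1-\theta/2$. Raising entries inside a leaf does not change the cut of any set constructed so far.

After the last round, apply Lemma~\ref{lem:solid} once more to the active leaves. The width stays at most $k_{T+1}=m$. The resulting leaves have total volume at most $2\theta\Lambda$. They are solid, so each satisfies $\pi(S)+\sigma_S(Z_S)\le\vol(S)$.

All raises together add at most $\sum_{j\ge0}\frac\theta2(1-\frac\theta2)^j\Lambda=\Lambda$ to the volume of $U$. The leaves with outcome (a) are disjoint, so their total volume is at most $2\Lambda$. The sum in the lemma is thus at most $8\beta\Lambda+2\theta\Lambda\le10\beta\Lambda$.
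\end{proof}

\subsection{The Dynamic Program}\label{sec:table}

Let $\mathcal S$ be the family of nonempty sets $S\subseteq V-r$ with $|\delta_H(S)|\le m$. A \emph{partial pair} on $S\in\mathcal S$ is a pair $(L,X)$ with $L\subseteq E[S]\cup\delta(S)$, $X\subseteq S$ and $|\delta_L(S)|\le m$. Let $Z$ be the set of ends in $S$ of the edges in $\delta_L(S)$. The \emph{type} of the partial pair consists of the set $\delta_L(S)$ and, for each $Y\subseteq Z$, the two numbers
\begin{gather*}
\min\{|\delta_L(B)\cap E[S]|:\ B\subseteq S,\ B\cap Z=Y\},\\
\min\{|\delta_L(B)\cap E[S]|:\ B\subseteq S,\ B\cap Z=Y,\ B\cap X\ne\emptyset\}.
\end{gather*}
Values above $2$, and minima over the empty set, are replaced by $2$. There are polynomially many types, and a type can be computed by minimum cut computations. The \emph{restriction} of a pair $(K,W)$ to $S$ is $(K\cap(E[S]\cup\delta(S)),\,W\cap S)$.

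\begin{lemma}\label{lem:replace}
Suppose that the restriction of a rooted pair $(K,W)$ to $S\in\mathcal S$ is a partial pair. Replacing it by a partial pair $(L,X)$ of the same type gives a rooted pair.
\end{lemma}
\begin{proof}
Suppose that $B\subseteq V-r$ meets $(W\setminus S)\cup X$ and is left by at most one edge of the new edge set. As the types agree, there is a set $B'\subseteq S$ with $B'\cap Z=B\cap Z$ and $|\delta_K(B')\cap E[S]|\le|\delta_L(B)\cap E[S]|$, such that $B'$ meets $W$ if $B$ meets $X$. Then $(B\setminus S)\cup B'$ meets $W$. An edge of $K\setminus E[S]$ leaves this set exactly if it leaves $B$. So at most one edge of $K$ leaves it, a contradiction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:dp}]
We process the sets $S\in\mathcal S$ in order of increasing size. For each type, we store a partial pair of largest $f$-value among the following candidates, where $Q$ ranges over the subsets of $\delta(S)$ of size at most $m$:
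\begin{enumerate}[itemsep=0pt]
\item $(Q,\emptyset)$ and $(Q,S)$, if $|S|=1$;
\item $(Q\cup J_S(Z),\emptyset)$, where $Z$ is the set of ends of $Q$ in $S$, if $\sigma_S(Z)<\infty$;
\item every partial pair that is the union of stored pairs on two sets $S_1,S_2\in\mathcal S$ that partition $S$.
\end{enumerate}
We return a rooted pair of largest $f$-value among the stored pairs and $(\emptyset,\emptyset)$. This takes polynomial time.

For the analysis, take the decomposition of Lemma~\ref{lem:decomposition}. Each of its sets $S$ lies in $\mathcal S$ and has $|\delta_{K^*}(S)|\le m$. Start with $(K,W)=(K^*,W^*)$. For each non-singleton leaf $S$ in turn, replace $K\cap E[S]$ by $J_S(Z_S)$ and remove $S$ from $W$.

The pair stays rooted. To see this, let $B\subseteq V-r$ meet $W\setminus S$. If $B$ splits $Z_S$, then $J_S(Z_S)$ has two edges in $\delta(B)$. Otherwise, one of the sets $B\cup S$ and $B\setminus S$ agrees with $B$ on $Z_S$. Two edges of the old set $K$ leave that set. They are not in $E[S]$, so they are kept, and they also leave $B$.

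Each replacement lowers $f$ by at most $\pi(S)+2(1+\alpha)\sigma_S(Z_S)$. By Lemma~\ref{lem:decomposition}, the total loss is at most $40\beta\Lambda=\eta\Lambda$.

Now go through the decomposition from the leaves to the root. When we reach a set $S$, the restriction of the current pair to $S$ is a candidate: of the first or second kind at a leaf, and of the third kind at an inner node. Replace it by the stored pair of the same type. This does not lower $f$, keeps the pair rooted by Lemma~\ref{lem:replace}, and does not change the restriction to any set disjoint from $S$. At the end, the current pair equals its restriction to $U$, so it is stored. Its $f$-value is at least $f(K^*,W^*)-\eta\Lambda$, and $\Lambda\le\pi(U)+\sum_{e\in E[U]}c_ex_e+c(K^*)$.
\end{proof}

\begin{thebibliography}{CDKS26}

\bibitem[Adj17]{A17}
D.~Adjiashvili.
\newblock Beating approximation factor two for weighted tree augmentation with bounded costs.
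\newblock In {\em SODA}, pages 2384--2399, 2017.

\bibitem[AM26]{AM26}
M.~Alimi and T.~M\"omke.
\newblock A $3/2$-approximation for matching augmentation relative to the cut LP.
\newblock arXiv:2612.37593, 2026.

\bibitem[BJJ83]{BJJ83}
J.-C.~Bermond, B.~Jackson, and F.~Jaeger.
\newblock Shortest coverings of graphs with cycles.
\newblock {\em J. Combin. Theory Ser. B}, 35(3):297--308, 1983.

\bibitem[CDKS26]{CDKS26}
V.~Cohen-Addad, M.~Drygala, N.~Klein, and O.~Svensson.
\newblock A strong linear programming relaxation for weighted tree augmentation.
\newblock arXiv:2603.29582, 2026.

\bibitem[CK08]{CK08}
C.~Chekuri and N.~Korula.
\newblock Min-cost 2-connected subgraphs with $k$ terminals.
\newblock arXiv:0802.2528, 2008.

\bibitem[CTZ21]{CTZ21}
F.~Cecchetto, V.~Traub, and R.~Zenklusen.
\newblock Bridging the gap between tree and connectivity augmentation: unified and stronger approaches.
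\newblock In {\em STOC}, pages 370--383, 2021.

\bibitem[GJT22]{GJT22}
F.~Grandoni, A.~Jabal Ameli, and V.~Traub.
\newblock Breaching the 2-approximation barrier for the forest augmentation problem.
\newblock In {\em STOC}, 2022.

\bibitem[GLS88]{GLS88}
M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver.
\newblock {\em Geometric Algorithms and Combinatorial Optimization}.
\newblock Springer, 1988.

\bibitem[HK26]{HK26}
F.~Hommelsheim and J.~Kollenberg.
\newblock Breaking the factor-two barrier for bounded-cost weighted two-edge-connected spanning subgraph.
\newblock arXiv:2612.07810, 2026.

\bibitem[HLL25]{HLL25}
F.~Hommelsheim, A.~Lindermayr, and Z.~Liu.
\newblock A better-than-$5/4$-approximation for two-edge connectivity.
\newblock arXiv:2509.19655, 2025.

\bibitem[Hom25]{H25}
F.~Hommelsheim.
\newblock Improved approximation algorithms for path and forest augmentation via a novel relaxation.
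\newblock arXiv:2505.15324, 2025.

\bibitem[Jai01]{J01}
K.~Jain.
\newblock A factor 2 approximation algorithm for the generalized Steiner network problem.
\newblock {\em Combinatorica}, 21(1):39--60, 2001.

\bibitem[Kor26]{K26}
G.~Kortsarz.
\newblock A $4/3$ ratio approximation algorithm for the tree augmentation problem by deferred local-ratio and climbing.
\newblock arXiv:2601.09219, 2026.

\bibitem[KV94]{KV94}
S.~Khuller and U.~Vishkin.
\newblock Biconnectivity approximations and graph carvings.
\newblock {\em J. ACM}, 41(2):214--235, 1994.

\bibitem[LNSS09]{LNSS09}
L.~C.~Lau, J.~Naor, M.~R.~Salavatipour, and M.~Singh.
\newblock Survivable network design with degree or order constraints.
\newblock {\em SIAM J. Comput.}, 39(3):1062--1087, 2009.

\bibitem[Mar11]{M11}
D.~Marx.
\newblock Important separators and parameterized algorithms.
\newblock Invited talk, {\em WG}, 2011.

\bibitem[Sch03]{S03}
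A.~Schrijver.
\newblock {\em Combinatorial Optimization: Polyhedra and Efficiency}.
\newblock Springer, 2003.

\bibitem[TZ22]{TZ22}
V.~Traub and R.~Zenklusen.
\newblock Local search for weighted tree augmentation and Steiner tree.
\newblock In {\em SODA}, pages 3253--3272, 2022.

\bibitem[TZ23]{TZ23}
V.~Traub and R.~Zenklusen.
\newblock A $(1.5+\eps)$-approximation algorithm for weighted connectivity augmentation.
\newblock In {\em STOC}, 2023.

\end{thebibliography}

\end{document}
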